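\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\newcommand{\R}{{\mathbb R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dvg}{{\rm div}\,}
\newcommand{\tr}{{\rm tr}\,}
\newcommand{\id}{{\rm id}}
\newcommand{\X}{{\mathcal X}}
\newcommand{\D}{{\mathcal D}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Morse index and symmetry]{Morse index and symmetry of solutions\\ for elliptic systems of arbitrary order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On montre qu'une borne sur l'indice de Morse impose la sym\'etrie des solutions de syst\`emes elliptiques d'ordre quelconque, sans hypoth\`ese de signe, de convexit\'e ou de coop\'erativit\'e.
\vskip3pt\noindent
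We prove that a finite energy solution of $(-\Delta)^su=\nabla F(u)$ on $\R^n$, $s>0$, with Morse index $k\leq n-\max\{2,2s\}$ is rotationally symmetric about an affine subspace of dimension $k-1$. No sign, convexity or cooperativity is assumed. The same holds for local minimizers under $k$ constraints, and there is an analogue for quasi-linear systems. It follows that least energy solutions are radial for all $s\geq1$ and $n\geq 2s+1$, and that the Faber--Krahn inequality holds for $(-\Delta)^m$ whenever $n>2m$.
\end{abstract}

\maketitle

\section{Introduction}
This paper shows that the Morse index controls the symmetry of the solutions $u:\R^n\to\R^N$ of
\begin{equation}\label{eq}
(-\Delta)^su=f(u)\quad\text{in $\D'(\R^n)$},\qquad f=\nabla F,
\end{equation}
where $0<s<n/2$ is real, and of a class of quasi-linear systems. Let $D^{s,2}$ be the completion of $C_c^\infty$ for the norm $[u]_s=(\int|\xi|^{2s}|\hat u|^2)^{1/2}$. It embeds in $L^{2^*}$, $2^*=2n/(n-2s)$. The energy is
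$$
I(u)=J(u)-V(u),\qquad J(u)=\tfrac12[u]_s^2,\qquad V(u)=\int_{\R^n}F(u),
$$
and $u$ has {\em finite energy} if $u\in D^{s,2}$ and $F(u)\in L^1$. A {\em least energy solution} minimizes $I$ among the nonzero solutions of finite energy. The {\em Morse index} of a solution is the largest dimension of a subspace of $C_c^\infty$ on which the second variation $[\varphi]_s^2-\int D^2F(u)(\varphi,\varphi)$ is negative definite. We call $u$ {\em symmetric about} an affine subspace $P$ if it is invariant under every isometry fixing each point of $P$. When $P$ is a point, this is radial symmetry.

For $s=1$, least energy solutions were constructed by Berestycki and Lions \cite{BL} and by Brezis and Lieb \cite{BrL}. Their symmetry follows from the reflection arguments of Lopes \cite{Lo} and Mari\c s \cite{Ma}. The latter proved that $C^1$ global minimizers of isotropic autonomous first order functionals under $k\leq n-1$ constraints are symmetric about a subspace of dimension $k-1$. This was applied to least energy solutions by Byeon, Jeanjean and Mari\c s \cite{BJM}, and to quasi-linear equations by Jeanjean and Squassina \cite{JS}, whose paper is our starting point. For $0<s<1$ see \cite{LM}.

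Reflection has two limits. It needs a global minimizer, since the reflected function need not be close to $u$. It also needs a low order, since an even reflection has in general infinite energy for $s\geq3/2$. Regarding the first point, symmetry has been derived from the Morse index by the maximum principle, for scalar equations and cooperative systems with $f$ or its derivative convex \cite{PW,GPW,DGP}. Under those hypotheses one even gets an axis of symmetry for indices up to about $n$. See also \cite{AT} for biradial solutions. Regarding the second point, ground states for $s=2$ and general $f$ were obtained in \cite{MS}, and the Fourier rearrangement of Lenzmann and Sok \cite{LS} gives symmetry for every $s$ when the nonlinear term of the energy is an even integer power.

\subsection{Main results in the case of $(-\Delta)^s$}

\begin{theorem}\label{main}
Let $s>0$, let $k$ be an integer with
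\begin{equation}\label{range}
1\leq k\leq n-\max\{2,2s\},
\end{equation}
and let $u$ have finite energy. Assume one of the following:
\begin{itemize}
\item[(a)] $F\in C^2(\R^N)$ and $u$ is a locally bounded solution of \eqref{eq} with Morse index at most $k$;
\item[(b)] $F,H_1,\dots,H_k$ are Borel functions and $u$ is a local minimizer of $I$, for the norm of $D^{s,2}$, under the constraints $H_i(u)\in L^1$, $\int H_i(u)=c_i$.
\end{itemize}
Then $u$ is symmetric about an affine subspace of dimension $k-1$.
\end{theorem}

For instance, every bounded finite energy solution of index one of any system $-\Delta u=\nabla F(u)$ in $\R^n$, $n\geq3$, is radial. This is false for $n=2$, and the dimension $k-1$ cannot be lowered (Remarks \ref{sharp1} and \ref{sharp2}).

Next let $F\in C^1(\R^N)$, $F(0)=0$, and assume that
\begin{gather}
\limsup_{v\to0}F(v)/|v|^{2^*}\leq0;\label{F1}\\
F(v_0)>0\ \text{ for some $v_0\in\R^N$};\label{F2}\\
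|f(v)|\leq C(1+|v|^{q-1})\ \text{ for some $1<q<2^*$}.\label{F3}
\end{gather}

\begin{theorem}\label{least}
Let $s\geq1$, $n\geq2s+1$, and assume \eqref{F1}-\eqref{F3}. Then \eqref{eq} has a least energy solution, and every least energy solution is radial about some point.
\end{theorem}

For integer $s$ this covers the whole range $n>2s$. Since $H_1$ may be the characteristic function of $\{v\neq0\}$, Theorem \ref{main} also applies to shape optimization. For an integer $m\geq1$ put $\lambda_m(\Omega)=\inf\{[v]_m^2:v\in H^m_0(\Omega),\ \int v^2=1\}$.

\begin{theorem}\label{FK}
Let $n>2m$, let $\Omega\subset\R^n$ be a nonempty open set of finite measure, and let $B$ be a ball with $|B|=|\Omega|$. Then $\lambda_m(\Omega)\geq\lambda_m(B)$. Equality implies that $\Omega$ is a ball up to a null set.
\end{theorem}

The point here is that the order is arbitrary. For $m=2$ this is Rayleigh's problem for the clamped plate: see \cite{Na,AB} for $n=2,3$ and \cite{Su,DSZ} for $n=4,5$.

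\subsection{Main result in the quasi-linear case}
For $v\in\R^N$ and $\xi\in\R^{N\times n}$ let
\begin{equation}\label{j}
j(v,\xi)=\sum_{l=1}^{l_0}\big(\tr(\xi^Tg_l(v)\xi)\big)^{p/2},\qquad C^{-1}|\xi|^p\leq j(v,\xi)\leq C|\xi|^p,
\end{equation}
where $1<p<n$ and the $g_l$ are Borel maps into the symmetric nonnegative matrices. Examples are $|Du|^p$ and $\sum_\alpha|Du^\alpha|^p$. For $N=1$ this class contains all the rotation invariant Lagrangians of \cite{JS}. We now set $J(u)=\int j(u,Du)$ on $D^{1,p}$, so that $I=J-V$ corresponds to
\begin{equation}\label{eqq}
-\dvg(j_\xi(u,Du))+j_v(u,Du)=f(u).
\end{equation}

\begin{theorem}\label{quasi}
Assume \eqref{j} and $1\leq k\leq n-\max\{2,p\}$. Let $u\in D^{1,p}$ with $F(u)\in L^1$. Suppose either that $j,F,u$ are $C^2$ and $u$ solves \eqref{eqq} with Morse index at most $k$, or that {\rm(b)} holds with $D^{1,p}$ in place of $D^{s,2}$. Then $u$ is symmetric about an affine subspace of dimension $k-1$.
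\end{theorem}

Our approach is to deform $u$ along the conformal vector fields of the spheres that surround a subspace $P$. The sum of the resulting second variations does not involve $F$, and it is nonpositive when the codimension of $P$ is large enough. For $s>1$ this comes down to an inequality for the Gamma function. A topological argument then selects $P$ so that none of these variations is negative.

Averaging second variations over conformal fields goes back to Lawson and Simons \cite{LaS} and Xin \cite{Xin}, who used it to exclude stable objects on spheres. Balancing test functions by the choice of a center is familiar from Hersch \cite{He}, and the topological fact we need is the one behind the center transversal theorem \cite{ZV}. We also use Derrick's instability under dilations \cite{De}. We make no claim outside the stated ranges; in particular we do not treat $s>1$ with $n<2s+1$.

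\section{The case of $(-\Delta)^s$}

\subsection{Conditions $\boldsymbol{(C1)}$-$\boldsymbol{(C3)}$}
This subsection applies to both choices of $J$. For a Lipschitz vector field $X$ with $\|DX\|_\infty<1$ put
$$
u_X=u\circ(\id+X)^{-1}.
$$
For $X\in C_c^\infty(\R^n,\R^n)$ let $\delta I(X)$ and $Q(X)=\delta^2I(X)$ be the first and second derivatives of $I(u_{tX})$ at $t=0$, and likewise for $J$ and $V$. We shall see that they exist for every $u$ of finite energy. We write $Q(X,W)$ for the bilinear form of $Q$, and call $u$ {\em stationary} if $\delta I=0$.

Set $d=n-k+1\geq3$. An affine subspace of dimension $k-1$ is uniquely written $P=a+E^\perp$, where $E$ is a linear subspace of dimension $d$ and $a\in E$. With $\pi_E$ the orthogonal projection, put
$$
y=\pi_Ex-a,\qquad z=x-\pi_Ex,\qquad r=|y|,\qquad\theta=y/r.
$$
For $e\in E$ define the Lipschitz fields
$$
X_e=re-(e\cdot\theta)y,\qquad Y_e=(e\cdot\theta)y .
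$$
We write $X_i,Y_i$ when $e$ runs through an orthonormal basis $e_1,\dots,e_d$ of $E$, and $Xv=Dv\,X$. Thus the $X_iv$ are the components of the gradient of $v$ in $\theta\in S^{d-1}$.

Sums over $i$ of bilinear expressions do not depend on the basis, so at a given point we may take $e_1=\theta$. Put $\Theta=\theta\otimes\theta$, $\Pi=\pi_E-\Theta$, and $\gamma=\beta-1$ for $\beta\in\R$. The matrices $M_i=D(X_i+\beta Y_i)$ are then
\begin{equation}\label{M}
M_1=\beta\Theta+\gamma\Pi,\qquad M_i=e_i\otimes\theta+\gamma\,\theta\otimes e_i\quad(i\geq2).
\end{equation}
It follows that
\begin{gather}
\dvg X_e=-(d-1)\,e\cdot\theta,\qquad\sum_iDX_i\,X_i=-(d-1)y,\qquad\sum_iX_i^2=\Delta_\theta,\label{ident}\\
\sum_i\big((\tr M_i)^2-\tr M_i^2\big)=\gamma^2d(d-1).\label{det}
\end{gather}

Let $\X_P$ be the span of $C_c^\infty(\R^n,\R^n)$, the affine fields, and the fields $X_e,Y_e$. The identity field is denoted by $x$. If $P_h\to P$, we say that $X^h\in\X_{P_h}$ converges {\em tamely} to $X\in\X_P$ if it converges in $C^\infty_{\rm loc}(\R^n\setminus P)$ and
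\begin{equation}\label{tame}
|D^iX^h|\leq C_i\,{\rm dist}(\cdot,P_h)^{1-i}\qquad\text{for all $i\geq1$ and all $h$}.
\end{equation}
Every element of $\X_P$ is a tame limit of fields in $C_c^\infty$, with $P_h=P$. Indeed, if $\chi\in C_c^\infty(\R)$ equals $1$ near $0$, multiply affine fields by $\chi(|x|/h)$, and $X_e,Y_e$ by $\chi(|x|/h)(1-\chi(hr))$.

We shall use three conditions.
\vskip6pt\noindent
$\boldsymbol{(C1)}$ $\delta I$ and $Q$ extend to linear and bilinear forms on the spaces $\X_P$, continuous under tame convergence.
\vskip6pt\noindent
$\boldsymbol{(C2)}$ $Q(x)<0$, and there is $g\in L^1(\R^n)$ with $\int g>0$ such that $Q(x,X_e)=\int g\,e\cdot\theta$ for all $P$ and $e\in E$.
\vskip6pt\noindent
$\boldsymbol{(C3)}$ For every $P$ we have $\sum_iQ(X_i)\leq0$. If $\sum_iQ(X_i)=\sum_iQ(X_i,Y_i)=0$, then $u$ is symmetric about $P$.
\vskip6pt

\begin{proposition}\label{abstract}
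If {\bf(C1)-(C3)} hold and $Q$ has index at most $k$ on $C_c^\infty(\R^n,\R^n)$, then $u$ is symmetric about an affine subspace of dimension $k-1$.
\end{proposition}

\begin{proof}
Take a basis $(W_j)$ of a maximal negative subspace, with $Q(W_i,W_j)=-\delta_{ij}$, and add zero fields to have $k$ of them. Let $\Lambda(X)\in\R^k$ have components $\Lambda_j(X)=Q(W_j,X)$. The field $X+\sum\Lambda_j(X)W_j$ is $Q$-orthogonal to all $W_j$, so by maximality
$$
\widehat Q(X):=Q(X)+|\Lambda(X)|^2\geq0 .
$$
By {\bf(C1)} this holds on every $\X_P$, and $\Lambda(x)$ does not depend on $P$. As $Q(x)<0$, we have $\Lambda(x)\neq0$. After a rotation of $\R^k$ we may assume that $\Lambda_j(x)=0$ for $j\geq2$. Define $S_1(P),\dots,S_k(P)\in E$ by
$$
S_1\cdot e=Q(x,X_e),\qquad S_j\cdot e=\Lambda_j(X_e)\quad(j\geq2).
$$
They are continuous in $P$ by {\bf(C1)}. We claim that they have a common zero.

By {\bf(C2)} and dominated convergence, $S_1\cdot a/|a|\to-\int g$ as $|a|\to\infty$, uniformly in $E$. Fix $R$ such that $S_1\cdot a<0$ for $|a|=R$. The pairs $(E,a)$ with $|a|\leq R$ form a compact manifold with boundary, of dimension $d(n-d)+d=dk$. On it, $S=(S_1,\dots,S_k)$ is a section of the bundle with fibre $E^k$, which has rank $dk$. Fix orthonormal vectors $b_1,\dots,b_{k-1}\in\R^n$ and consider the section
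$$
S^0=(-a,\pi_Eb_1,\dots,\pi_Eb_{k-1}).
$$
Its only zero is $a=0$, $E=E_0:=\{b_1,\dots,b_{k-1}\}^\perp$. This zero is transversal, because $\pi_Eb_j=L^*b_j+O(|L|^2)$ when $E$ is the graph of $L:E_0\to E_0^\perp$. The linear homotopy from $S^0$ to $S$ has no zero on the boundary. By the homotopy invariance of the intersection number modulo two, $S$ vanishes at some $P$.

For this $P$ choose $t_i\in\R$ with $\Lambda(X_i+t_ix)=0$. Since $Q(x,X_i)=0$,
$$
0\leq\widehat Q(X_i+t_ix)=Q(X_i)+t_i^2Q(x).
$$
Summing, and using {\bf(C3)} and $Q(x)<0$, we get $t_i=0$ and $Q(X_i)=0$ for all $i$. Hence $\Lambda(X_i)=0$ and $\widehat Q(X_i)=0$. The Cauchy--Schwarz inequality for $\widehat Q$ gives $Q(X_i,Y_i)=0$, and {\bf(C3)} concludes the proof.
\end{proof}

\subsection{Some facts from harmonic analysis}
From now on in this section $J=\frac12[\,\cdot\,]_s^2$ and \eqref{range} holds, that is,
$$
d\geq\max\{3,2s+1\}.
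$$
We recall that, for $0\leq\alpha<d/2$, the space $\D_P=C_c^\infty(\R^n\setminus P)$ is dense in $D^{\alpha,2}$, and Hardy's inequality in the variable $y$ gives
\begin{equation}\label{hardy}
\|r^{-\alpha}v\|_{L^2}\leq C[v]_\alpha .
\end{equation}
For a function $\phi$ on $S^{d-1}$ let $\phi_\ell$ be its component in the spherical harmonics of degree $\ell$. We write $\|\cdot\|$ for $L^2$ norms and set
$$
\ell'=\ell+d-2,\qquad\nu_\ell=(\ell+\ell')/2,\qquad\text{so that }-\Delta_\theta\phi_\ell=\ell\ell'\phi_\ell .
$$

\begin{lemma}\label{sphere}
If $\phi$ is smooth and the sequence $(A_\ell)$ grows at most polynomially, then
$$
\sum_i\sum_{\ell\geq0}A_\ell\|(X_i\phi)_\ell\|^2=\sum_{\ell\geq1}\ell\ell'\,\frac{\ell A_{\ell+1}+\ell'A_{\ell-1}}{\ell+\ell'}\,\|\phi_\ell\|^2 .
$$
\end{lemma}

\begin{proof}
Let $Z$ be a spherical harmonic of degree $\ell\geq1$. Differentiating the harmonic functions $r^\ell Z$ and $r^{-\ell'}Z$ shows that $Z_i^-=X_iZ+\ell\theta_iZ$ and $Z_i^+=X_iZ-\ell'\theta_iZ$ are spherical harmonics of degrees $\ell-1$ and $\ell+1$. We have $X_iZ=(\ell'Z_i^-+\ell Z_i^+)/(\ell+\ell')$ and, since $\sum\theta_iX_i=0$,
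$$
\sum_i\|Z_i^-\|^2=\ell(\ell+\ell')\|Z\|^2,\qquad\sum_i\|Z_i^+\|^2=\ell'(\ell+\ell')\|Z\|^2 .
$$
The only possible cross terms come from a harmonic $W$ of degree $\ell+2$, and they vanish: $\sum_i\int Z_i^+W_i^-=\int(\nabla_\theta Z\cdot\nabla_\theta W-\ell'(\ell+2)ZW)=0$.
\end{proof}

Write $v=r^{s-d/2}g(r,z,\theta)$. If $k=1$, let $\tilde v(\tau,\theta)$ be the unitary Fourier transform of $g$ in $\log r$, and let $d\varsigma=d\tau$. If $k\geq2$, let $\hat g$ be the unitary Fourier transform in $z$ and put, for $\tau>0$,
$$
\tilde v(\tau,\zeta,\theta)=\int_0^\infty\hat g(r,\zeta,\theta)K_{i\tau}(|\zeta|r)\frac{dr}r,\qquad d\varsigma=\frac2{\pi^2}\tau\sinh(\pi\tau)\,d\tau\,d\zeta,
$$
where $K_{i\tau}$ is the modified Bessel function. By the Plancherel theorems for the Fourier and Kontorovich--Lebedev transforms \cite{Yak}, $v\mapsto\tilde v$ is an isometry from $L^2(r^{-2s}dx)$ into $L^2(d\varsigma\,d\theta)$. It does not act on $\theta$. Finally set
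$$
A_s(w)=4^s\left|\frac{\Gamma(\frac{w+1+s}2)}{\Gamma(\frac{w+1-s}2)}\right|^2 .
$$
The next formula is classical for $k=1$, see \cite{Yaf}. For $k\geq2$ the symbol appears in \cite{Ao}; we give a proof valid for all our values of $s$.

\begin{lemma}\label{diag}
For $v\in\D_P$ we have $[v]_s^2=\sum_\ell\int A_s(\nu_\ell+i\tau)\|\tilde v_\ell\|^2d\varsigma$.
\end{lemma}

\begin{proof}
Let $k\geq2$. After a Fourier transform in $z$ and a scaling, we may work on $\R^d$ with $|\zeta|=1$ and the operator $(1-\Delta)^s$. Let $Z$ be a harmonic of degree $\ell$ and $\nu=\nu_\ell$. The functions $\psi_\pm=r^{\pm s-d/2}K_{i\tau}(r)Z(\theta)$ are integrable, as $d>2s$. Their Fourier transforms at $b\theta$, $b>0$, equal $i^{-\ell}b^{1-d/2}Z(\theta)$ times
$$
\int_0^\infty r^{\pm s}K_{i\tau}(r)J_\nu(br)\,dr=\frac{2^{\pm s-1}b^\nu|\Gamma(\alpha_\pm)|^2}{\Gamma(\nu+1)}\,{}_2F_1(\alpha_\pm,\bar\alpha_\pm;\nu+1;-b^2),
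$$
where $\alpha_\pm=(\nu+1\pm s+i\tau)/2$, see \cite[6.576.3]{GR}. Euler's identity
$$
{}_2F_1(\alpha,\alpha';c;t)=(1-t)^{c-\alpha-\alpha'}{}_2F_1(c-\alpha,c-\alpha';c;t)
$$
then gives $(1-\Delta)^s\psi_+=A_s(\nu+i\tau)\psi_-$. Pairing with $v$ shows that the transform of $r^{2s}(1-\Delta)^sv$ has components $A_s(\nu_\ell+i\tau)\tilde v_\ell$. The formula follows from the isometry.
\end{proof}

Let $R_{ij}=y_i\partial_j-y_j\partial_i$. These operators are skew-symmetric for the scalar product $\langle\cdot,\cdot\rangle_s$ of $D^{s,2}$, and $\sum_{i<j}R_{ij}^2=\Delta_\theta$. For $v\in\D_P$ the two lemmas give
\begin{equation}\label{T}
{\mathcal T}(v):=\sum_i[X_iv]_s^2-\sum_{i<j}[R_{ij}v]_s^2=\sum_{\ell\geq1}\ell\ell'\int\mu_\ell(\tau)\|\tilde v_\ell\|^2d\varsigma,
\end{equation}
where, with $w=\nu_\ell+i\tau$,
$$
\mu_\ell(\tau)=\frac{\ell A_s(w+1)+\ell'A_s(w-1)}{\ell+\ell'}-A_s(w).
$$

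\subsection{Verification of conditions $\boldsymbol{(C1)}$-$\boldsymbol{(C3)}$}
Here $F$ is a Borel function and $u\neq0$ has finite energy.

\begin{lemma}\label{lemC1}
The maps $X\mapsto J(u_X)$ and $X\mapsto V(u_X)$ are smooth near $0$ on finite dimensional subspaces of $C_c^\infty$. Condition {\bf(C1)} holds, for $J$ and $V$ separately. For fixed fields, $\delta J$ and $\delta^2J$ are continuous quadratic forms in $u\in D^{s,2}$.
\end{lemma}

\begin{proof}
Let $X=\sum t_jW_j$, with $W_j\in\X_P$ and $t$ small, and let $\Phi=\id+X$. For $V$ everything follows by dominated convergence from
\begin{equation}\label{V}
V(u_X)=\int F(u)\det D\Phi .
\end{equation}
Write $s=m+\sigma$ with $m$ an integer and $0\leq\sigma<1$, and first let $u\in\D_P$. Put $U=(D^mu_X)\circ\Phi$. If $m=0$ then $U=u$. Otherwise the chain rule and \eqref{tame} give
$$
U=\sum_{i=1}^mc_i(t,x)D^iu,\qquad|c_i|+r|D_xc_i|\leq Cr^{i-m},
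$$
and the $t$-derivatives of $c_i$ obey the same bounds. By \eqref{hardy}, multiplication by such a function is bounded from $D^{m-i,2}$ to $L^2$ and from $D^{m-i+1,2}$ to $D^{1,2}$. By interpolation it is bounded from $D^{s-i,2}$ to $D^{\sigma,2}$. Hence $[\partial_t^\alpha U]_\sigma\leq C_\alpha[u]_s$ for every $\alpha$.

Changing variables, $J(u_X)=\frac12\int|U|^2\det D\Phi$ if $\sigma=0$, while for $\sigma>0$
\begin{gather*}
J(u_X)=C_{n,\sigma}\iint\frac{|U(x)-U(x')|^2}{|x-x'|^{n+2\sigma}}\,{\mathcal K}(x,x')\,dx\,dx',\\
{\mathcal K}(x,x')=\det D\Phi(x)\det D\Phi(x')\left(\frac{|x-x'|}{|\Phi(x)-\Phi(x')|}\right)^{n+2\sigma}.
\end{gather*}
The weights $\det D\Phi$ and $\mathcal K$ are bounded with all their $t$-derivatives. So each $t$-derivative of $J(u_X)$ is a quadratic form in $u$, bounded by $C[u]_s^2$, where $C$ depends on the fields only through the constants in \eqref{tame}. By density, $u_X\in D^{s,2}$ and $J(u_X)$ is smooth in $t$, with the same bounds, for every $u\in D^{s,2}$. Also $u_X\to u$ in $D^{s,2}$ as $t\to0$.

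Since the bounds are uniform, it is enough to check tame continuity when $u\in\D_P$, with $P$ the limit subspace. In that case the $t$-derivatives of $U$ converge in $C_c^\infty$, and those of the weights converge boundedly a.e. Dominated convergence applies.
\end{proof}

\begin{lemma}\label{lemC2}
If $u$ is stationary, then $(n-2s)J(u)=nV(u)$ and {\bf(C2)} holds.
\end{lemma}

\begin{proof}
By {\bf(C1)}, $\delta J=\delta V$ on $\X_P$. The field $x$ gives the stated identity, so $V(u)>0$. For $X\in\X_P$, scaling gives
$$
I(u_{\eps x+(1+\eps)tX})=(1+\eps)^{n-2s}J(u_{tX})-(1+\eps)^nV(u_{tX}).
$$
Taking the mixed derivative at $\eps=t=0$ we find
$$
Q(x,X)=(n-2s)\delta J(X)-n\,\delta V(X)=-2s\int F(u)\,\dvg X .
$$
Thus $Q(x)=-2snV(u)<0$, and by \eqref{ident} we may take $g=2s(d-1)F(u)$.
\end{proof}

The following inequality is where the restriction on the dimension is decisive.

\begin{lemma}\label{sign}
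If $s\neq1$ and $\ell\geq1$, then $\mu_\ell(\tau)<0$ for a.e.\ $\tau$.
\end{lemma}

\begin{proof}
The functional equation of $\Gamma$ gives $A_s(w\pm1)=|w\pm s|^2A_{s-1}(w)$. Put $R=A_s/A_{s-1}$ and $c=s(s-1)$. Then
\begin{gather}
\mu_\ell(\tau)=A_{s-1}(w)\big(|w|^2-s(d-2-s)-R(w)\big),\qquad w=\nu_\ell+i\tau,\label{mu}\\
R(w)R(w+1)=|w+s|^2|w+1-s|^2=|w(w+1)-c|^2.\label{RR}
\end{gather}

Let $s>1$, so that $0<c\leq s(d-2-s)$. Fix $\tau$ and let $w=\nu+i\tau$ with $\nu\geq d/2$. Then $|w|^2>c$, and by \eqref{RR} the function $H(w)=R(w)/(|w|^2-c)$ satisfies
$$
H(w)H(w+1)=1+\frac{c(1+4\tau^2)}{(|w|^2-c)(|w+1|^2-c)} .
$$
The right side is strictly decreasing in $\nu$, so $H(w)>H(w+2)>H(w+4)>\cdots$. By Stirling's formula this sequence tends to $1$. Therefore $R(w)>|w|^2-c$. As $\nu_\ell\geq d/2$, \eqref{mu} gives $\mu_\ell(\tau)<0$.

Let now $0<s<1$. Since $\mu_\ell$ depends only on $d$ and $s$, we may work in $\R^d$ with $P=\{0\}$. By Plancherel's theorem,
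$$
[v]_s^2=C_s\int_0^\infty N_t(v)t^{s-2}dt,\qquad N_t(v)=\min_{\psi\in H^1}\big(\|D\psi\|^2+t\|v-\psi\|^2\big).
$$
For $v\in\D_P$ the minimizer is the Schwartz function $\psi=t(t-\Delta)^{-1}v$, and the minimizer for $R_{ij}v$ is $R_{ij}\psi$. The fraction in Lemma \ref{sphere} equals $1$ for $A_\ell=1$, and it equals $\ell\ell'+3-d\leq\ell\ell'$ for $A_\ell=\ell\ell'$. Applying this on each sphere, we get
\begin{align*}
\sum_iN_t(X_iv)&\leq\sum_i\big(\|D(X_i\psi)\|^2+t\|X_i(v-\psi)\|^2\big)\\
&\leq\sum_{i<j}\big(\|D(R_{ij}\psi)\|^2+t\|R_{ij}(v-\psi)\|^2\big)=\sum_{i<j}N_t(R_{ij}v).
\end{align*}
Hence ${\mathcal T}\leq0$ on $\D_P$. Letting $\tilde v_\ell$ concentrate in \eqref{T} gives $\mu_\ell\leq0$. Now $\mu_\ell$ is real analytic, so it remains to see that it is not identically zero. We have $R(\nu+i\tau)=\varrho(\nu+i\tau)\varrho(\nu-i\tau)$, where
$$
\varrho(w)=2\,\frac{\Gamma(\frac{w+1+s}2)\Gamma(\frac{w+2-s}2)}{\Gamma(\frac{w+1-s}2)\Gamma(\frac{w+s}2)} .
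$$
The continuation of this product to complex $\tau$ has a pole where $\nu+i\tau=-1-s$. So it is not a polynomial in $\tau$, and \eqref{mu} concludes the proof.
\end{proof}

\begin{lemma}\label{lemC3}
If $u$ is stationary and $s\neq1$, then {\bf(C3)} holds.
\end{lemma}

\begin{proof}
For $v\in\D_P$ and $X\in\X_P$ we have, in $C_c^\infty$,
$$
v_{tX}=v-tXv+\tfrac{t^2}2\big(X^2v+(DX\,X)v\big)+O(t^3).
$$
So the variations of $J$ at $v$ are $\delta J(X)=-\langle Xv,v\rangle_s$ and
$$
\delta^2J(X)=[Xv]_s^2+\langle X^2v+(DX\,X)v,v\rangle_s .
$$
By \eqref{ident},
$$
\sum_i\delta^2J(X_i)-(d-1)\delta J(y)=\sum_i[X_iv]_s^2+\langle\Delta_\theta v,v\rangle_s={\mathcal T}(v).
$$
By Lemma \ref{lemC1} the left side extends $\mathcal T$ continuously to $D^{s,2}$. On the other hand \eqref{V} and \eqref{det} give, at $u$,
$$
\sum_i\delta^2V(X_i)=d(d-1)V(u)=(d-1)\delta V(y).
$$
Since $\delta I(y)=0$, we obtain $\sum_iQ(X_i)={\mathcal T}(u)$. Approximate $u$ in $D^{s,2}$ by functions in $\D_P$. By \eqref{hardy} their transforms converge to $\tilde u$ in $L^2$. Then \eqref{T}, Lemma \ref{sign} and Fatou's lemma yield
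$$
\sum_iQ(X_i)\leq\sum_{\ell\geq1}\ell\ell'\int\mu_\ell(\tau)\|\tilde u_\ell\|^2d\varsigma\leq0 .
$$
If the left side is zero, then $\tilde u_\ell=0$ for all $\ell\geq1$, so $u$ does not depend on $\theta$.
\end{proof}

Below we use interior elliptic regularity: for $u\in D^{s,2}$, $\alpha\geq0$ and $1<b<\infty$, if $(-\Delta)^su$ belongs to the Bessel potential space $H^{\alpha,b}_{\rm loc}$, then $u\in H^{\alpha+2s,b}_{\rm loc}$.

\begin{lemma}\label{reduction}
In case {\rm(a)}, $u$ is stationary and $Q$ has index at most $k$. In case {\rm(b)} the same is true after adding to $F$ a linear combination of the $H_i$.
\end{lemma}

\begin{proof}
(a) If $u\in H^\alpha_{\rm loc}$ with $\alpha\leq1$, then $f(u)\in H^\alpha_{\rm loc}$ and so $u\in H^{\alpha+2s}_{\rm loc}$. By iteration $u\in H^{s+1}_{\rm loc}$. For $X\in C_c^\infty$ the functions $\varphi_t=u_{tX}-u$ are uniformly bounded, have support in a fixed compact set, and satisfy $\varphi_t/t\to-Xu$ in $H^s$. Testing \eqref{eq} with $\varphi_t$ gives
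\begin{equation}\label{taylor}
I(u_{tX})-I(u)=\tfrac12[\varphi_t]_s^2-\int\big(F(u+\varphi_t)-F(u)-f(u)\cdot\varphi_t\big).
\end{equation}
Hence $\delta I(X)=0$ and $Q(X)=[Xu]_s^2-\int D^2F(u)(Xu,Xu)$. Mollifying the functions $Xu$, we see that the index of $Q$ is at most the Morse index.

(b) A linear relation among the functions $H_i(u)\in L^1$ also holds among the $H_i(u_X)$. So we may discard some constraints and assume that these functions are independent. The forms $L_i(X)=\int H_i(u)\dvg X$ are then independent on $C_c^\infty$, since an integrable function with zero gradient vanishes. Choose $W_j$ with $L_i(W_j)=\delta_{ij}$. For any $X$, apply the first and second order Lagrange conditions on the span of $X$ and the $W_j$. The multipliers are $\delta I(W_i)$, which do not depend on $X$. After adding $\sum\delta I(W_i)H_i$ to $F$, we get $\delta I=0$, and $Q\geq0$ on the common kernel of the $L_i$.
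\end{proof}

\noindent{\bf Proof of Theorem \ref{main}.}
We may assume $u\neq0$. For $s\neq1$, Lemmas \ref{reduction}, \ref{lemC1}, \ref{lemC2} and \ref{lemC3} allow us to apply Proposition \ref{abstract}. For $s=1$, replace Lemma \ref{lemC3} by Proposition \ref{propq} below, with $j=\frac12|\xi|^2$. \hfill$\Box$

\begin{remark}\label{sharp1}
Let $w$ be the ground state of $-\Delta w+w=|w|^{q-2}w$, $2<q<2^*$, which has Morse index one. If $x_1,\dots,x_k$ are affinely independent, then $(w(\cdot-x_1),\dots,w(\cdot-x_k))$ solves a decoupled system and has index $k$. Any subspace about which it is symmetric contains all the $x_i$. So the dimension $k-1$ is optimal.
\end{remark}

\begin{remark}
Let $n\geq\max\{3,2s+1\}$ and $1\leq q_0<q<2^*$. An optimizer of the Gagliardo--Nirenberg inequality $\|v\|_{L^q}\leq C[v]_s^\alpha\|v\|_{L^{q_0}}^{1-\alpha}$ minimizes $J(v)+c\int|v|^{q_0}$ at fixed $\int|v|^q$ for a suitable $c>0$, by the weighted arithmetic-geometric mean inequality. Thus every optimizer is radial. For $q_0=2$ and $q$ an even integer, compare \cite{LS}.
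\end{remark}

\subsection{Least energy solutions and the first eigenvalue}
We use a version of Lieb's lemma \cite{Li}: {\em if $(u_h)$ is bounded in $D^{s,2}$ and $|\{|u_h|>\eps\}|\geq\eps$ for some $\eps>0$, then a subsequence of translates has a nonzero weak limit.} Indeed, let $\eta$ be a Schwartz function whose convolution multiplier takes values in $[0,1]$ and equals $1$ on a large ball. Then $\|u_h-\eta*u_h\|$ is uniformly small, so $|\eta*u_h|\geq\eps/2$ at some point, which we translate to the origin.

\medskip\noindent{\bf Proof of Theorem \ref{least}.}
The existence part follows \cite{BrL,JS}. Let $T=\inf\{J(v):V(v)=1\}$ and $\vartheta=1-2s/n$. A function equal to $v_0$ on a large ball, and cut off in a layer of width one, has $V>0$. Moreover $F^+(v)\leq C|v|^{2^*}$. Hence $0<T<\infty$ and, by scaling,
\begin{equation}\label{scal}
J(v)\geq T\,V(v)^\vartheta\qquad\text{whenever $V(v)>0$}.
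\end{equation}
Let $(u_h)$ be a minimizing sequence. Since $F^+(v)=o(|v|^{2^*})$ at $0$ and at infinity, Lieb's lemma applies. So we may assume that $u_h\to u\neq0$ weakly, a.e.\ and in $L^q_{\rm loc}$. Then $J(u)\leq T$, and $F(u)\in L^1$ by Fatou's lemma.

For $X\in C_c^\infty$ and small $t$, the function $u_{tX}-u$ has compact support. Apply \eqref{scal} to $u_h+u_{tX}-u$ and let $h\to\infty$:
$$
T+J(u_{tX})-J(u)\geq T\big(1+V(u_{tX})-V(u)\big)^\vartheta .
$$
Thus $\delta J(X)=\vartheta T\delta V(X)$. By Lemma \ref{lemC1} this extends to the field $x$ and gives $J(u)=TV(u)$. So $0<V(u)\leq1$, and \eqref{scal} forces $V(u)=1$. Differentiating \eqref{scal} at $u$ gives $(-\Delta)^su=\vartheta Tf(u)$. Therefore a dilate of $u$ solves \eqref{eq} and realizes equality in \eqref{scal}.

Now let $v\neq0$ be any finite energy solution. As $q<2^*$, the usual bootstrap gives $v\in L^\infty_{\rm loc}$, and then $v\in H^{2s}_{\rm loc}\subset H^{s+1}_{\rm loc}$. The right side of \eqref{taylor} is $o(t)$ for $F\in C^1$, so $v$ is stationary. By Lemma \ref{lemC2}, $V(v)=\vartheta J(v)$. Hence $I(v)=(1-\vartheta)J(v)$, and \eqref{scal} reads $J(v)^{1-\vartheta}\geq T\vartheta^\vartheta$. So the least energy solutions are exactly the solutions realizing equality in \eqref{scal}. They minimize $J$ under one constraint, and Theorem \ref{main}(b) shows that they are radial. \hfill$\Box$

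\medskip\noindent{\bf Proof of Theorem \ref{FK}.}
Let $\lambda>0$ be the infimum of $[v]_m^2/\|v\|^2$ over the nonzero $v\in H^m(\R^n)$ with $|\{v\neq0\}|\leq1$. We show that it is attained, and that $\{u\neq0\}$ is a.e.\ equal to a ball of measure one for every extremal $u$. Since $\lambda_m(\Omega)$ is attained, the theorem then follows by scaling.

{\em Existence.} Let $(u_h)$ be minimizing, with $\|u_h\|=1$. We have $\int_{\{|u_h|>1/2\}}u_h^2\geq3/4$ and a bound in $L^{2^*}$, so by Lieb's lemma we may assume $u_h\to u\neq0$ weakly and a.e. Then $|\{u\neq0\}|\leq1$. Let $\chi_R=\chi(|x|/R)$, with $0\leq\chi\leq1$. In the inequality $[(1-\chi_R)u_h]_m\geq\sqrt\lambda\,\|(1-\chi_R)u_h\|$, write $u_h=u+(u_h-u)$, and let $h\to\infty$ and then $R\to\infty$. Leibniz' rule and Rellich's theorem give $\lim[u_h-u]_m^2\geq\lambda\lim\|u_h-u\|^2$. This says $\lambda-[u]_m^2\geq\lambda(1-\|u\|^2)$, so $u$ is extremal.

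{\em Reduction to balls and annuli.} Any extremal $u$ minimizes $[v]_m^2-\lambda\|v\|^2$ at fixed $|\{v\neq0\}|$. By Theorem \ref{main}(b), after a translation $u=U(r)$, with $U\in C^{m-1}(0,\infty)$. Let $O$ be the open set where $(U,\dots,U^{(m-1)})\neq0$. By Rolle's theorem the zeros of $U$ in $O$ are isolated. The components of $O$ define disjoint radial sets $\Omega_i$ with $\sum|\Omega_i|\leq1$, and $u_i=u\,1_{\Omega_i}\in H^m$. By scaling,
$$
\lambda\sum\|u_i\|^2=[u]_m^2\geq\sum[u_i]_m^2\geq\lambda\sum|\Omega_i|^{-2m/n}\|u_i\|^2 .
$$
So there is a single set $\Omega_1=\{a<r<b\}$, of measure one. We must show that $a=0$.

{\em Exclusion of annuli.} Suppose $a>0$ and put $L=(-\Delta)^m-\lambda$. Then $u$ is a first eigenfunction of $\Omega_1$, smooth up to the boundary. We shall lower the quotient by moving the hole. Let $\xi$ be smooth and radial, equal to $1$ near $\{r\leq a\}$ and to $0$ near $\{r\geq b\}$. For $\varphi\in C_c^\infty(\Omega_1)$ and small $t$, the function
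$$
v_t=\xi\,u(\cdot+te_1)+(1-\xi)u+t\varphi
$$
lies in $H^m_0$ of the domain $B(0,b)\setminus\overline{B(-te_1,a)}$, which has measure one. Hence the integral of $v_tLv_t$ over this domain is nonnegative, and it vanishes for $t=0$. The integrand is supported in a fixed compact subset of $\Omega_1$. With $\eta=\xi\partial_1u$, the coefficient of $t^2$ gives
$$
\int_{\Omega_1}(\eta+\varphi)L(\eta+\varphi)+\frac12\int_{\Omega_1}uL(\xi\partial_1^2u)\geq0 .
$$
Write $\xi\partial_1^2u=\partial_1\eta-\partial_1\xi\,\partial_1u$. The last integral becomes $-\int\partial_1u\,[L,\xi]\partial_1u$. It vanishes, because the commutator is skew-symmetric and has compactly supported coefficients. By density we obtain, for all $\varphi\in H_0^m(\Omega_1)$,
\begin{equation}\label{hole}
\int_{\Omega_1}(\eta+2\varphi)L\eta+[\varphi]_m^2-\lambda\|\varphi\|^2\geq0 .
\end{equation}

On harmonics of degree $\ell$, the operator $(-\Delta)^m$ acts as
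$$
{\mathcal A}_\ell=\big(-r^{1-n-\ell}\,\partial_r\,r^{2\ell+n-1}\,\partial_r\,r^{-\ell}\big)^m .
$$
By Rolle's theorem it is disconjugate: a nonzero element of its kernel has at most $2m-1$ zeros in $[a,b]$, counted with multiplicity. Let ${\mathcal G}_\ell$ be its inverse in $L^2((a,b),r^{n-1}dr)$ under Dirichlet conditions. By the sign theorem for Green functions of disconjugate operators \cite[Chapter 3]{Co}, ${\mathcal G}_\ell$ has a positive kernel, and ${\mathcal G}_\ell h$ has zeros of order exactly $m$ at $a$ and $b$ when $h\geq0$, $h\not\equiv0$. Since $U$ belongs to the largest eigenvalue of ${\mathcal G}_0$, we may assume
$$
U>0,\qquad U^{(m)}(a)>0,\qquad(-1)^mU^{(m)}(b)>0 .
$$
Moreover $\lambda\|{\mathcal G}_1\|<1$, since otherwise there would be a nonradial extremal $h(r)\theta_1$.

Let $h_0$ solve ${\mathcal A}_1h_0=0$, with zeros of order $m-1$ at $a$ and $m$ at $b$, and $h_0^{(m-1)}(a)=U^{(m)}(a)$. It can have no further zero, so it is positive in $(a,b)$ and $(-1)^mh_0^{(m)}(b)>0$. The function $h=\sum_{j\geq0}(\lambda{\mathcal G}_1)^jh_0$ solves ${\mathcal A}_1h=\lambda h$ and has the same Dirichlet data as $h_0$. Since $h\geq h_0$, we have $(-1)^mh^{(m)}(b)>0$.

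Put $\psi=h(r)\theta_1$. Then $L\psi=0$ and $\varphi=\psi-\eta\in H_0^m(\Omega_1)$. For this $\varphi$ the left side of \eqref{hole} equals
$$
\int_{\Omega_1}\psi L\eta=-\int_{\Omega_1}\psi L\big((1-\xi)\partial_1u\big)=-b^{n-1}h^{(m)}(b)U^{(m)}(b)\int_{S^{n-1}}\theta_1^2<0 .
$$
Here we used Green's formula, in which only one boundary term survives, as $h$ and $U'$ vanish at $b$ to orders $m$ and $m-1$. This contradicts \eqref{hole}. \hfill$\Box$

\section{The quasi-linear case}
Now $J(u)=\int j(u,Du)$, with $j$ as in \eqref{j}, and $d\geq\max\{3,p+1\}$.

\begin{proposition}\label{propq}
Let $u\in D^{1,p}$, $u\neq0$, with $F(u)\in L^1$. Then {\bf(C1)} holds. If $u$ is stationary, {\bf(C2)} and {\bf(C3)} hold as well.
\end{proposition}

\begin{proof}
With $\Phi=\id+X$ we have
$$
I(u_X)=\int\big(j(u,Du\,(D\Phi)^{-1})-F(u)\big)\det D\Phi .
$$
Let $j_l$ be the $l$-th term of $j(u,Du)$. Where $j_l>0$, let $G_l$ be the nonnegative matrix $Du^Tg_l(u)Du$ divided by its trace. The $l$-th term of $j(u,Du\,B)$ is $j_l\,(\tr B^TG_lB)^{p/2}$. It is smooth in $B$ near the identity, with derivatives bounded by $Cj_l$. So we may differentiate under the integral. With $M=DX$ and $\mathcal L=j(u,Du)-F(u)$,
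\begin{align*}
\delta I(X)&=\int{\mathcal L}\,\tr M-p\sum_l\int j_l\,\tr(G_lM),\\
Q(X)&=\int{\mathcal L}\big((\tr M)^2-\tr M^2\big)+p(p-2)\sum_l\int j_l\,(\tr G_lM)^2\\
&\quad+p\sum_l\int j_l\,\tr\big(G_l(2M^2+MM^T-2(\tr M)M)\big).
\end{align*}
Dominated convergence gives {\bf(C1)}. The proof of Lemma \ref{lemC2}, with $p$ in place of $2s$, gives {\bf(C2)}.

For {\bf(C3)} put $\rho_l=\tr(G_l\Theta)$ and $\omega_l=\tr(G_l\Pi)$. They are nonnegative, and $\rho_l+\omega_l\leq1$. From $\delta I(y)=0$ we get
\begin{equation}\label{virial}
d\int{\mathcal L}=p\sum_l\int j_l(\rho_l+\omega_l).
\end{equation}
The matrices \eqref{M} satisfy
\begin{gather*}
\sum_iM_i^2=(\beta^2+(d-1)\gamma)\Theta+\beta\gamma\Pi,\\
\sum_iM_iM_i^T=(\beta^2+(d-1)\gamma^2)\Theta+(1+\gamma^2)\Pi,\\
\sum_i(\tr M_i)M_i=(\beta+(d-1)\gamma)(\beta\Theta+\gamma\Pi),\\
\sum_i(\tr G_lM_i)^2=(\beta\rho_l+\gamma\omega_l)^2+\beta^2|\Pi G_l\theta|^2 .
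\end{gather*}
We insert these and \eqref{det} in the formula for $Q$, and eliminate $\int\mathcal L$ by \eqref{virial}:
\begin{multline*}
\sum_iQ(X_i+\beta Y_i)=p\sum_l\int j_l\Big(\beta^2\rho_l+\big(1-(d-2)\gamma^2\big)\omega_l\\
+(p-2)\big((\beta\rho_l+\gamma\omega_l)^2+\beta^2|\Pi G_l\theta|^2\big)\Big).
\end{multline*}
Recalling that $\gamma=\beta-1$, the terms of order zero and one in $\beta$ give
\begin{align*}
\sum_iQ(X_i)&=p\sum_l\int j_l\,\omega_l\big(3-d+(p-2)\omega_l\big)\leq0,\\
\sum_iQ(X_i,Y_i)&=p\sum_l\int j_l\,\omega_l\big(d-2-(p-2)(\rho_l+\omega_l)\big)\geq p\sum_l\int j_l\,\omega_l,
\end{align*}
because $d\geq\max\{3,p+1\}$. If the second sum vanishes, then $j_l\omega_l=0$ a.e.\ for every $l$. This means $j(u,Du\,\Pi)=0$, so $Du\,\Pi=0$ and $u$ does not depend on $\theta$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{quasi}.}
We may assume $u\neq0$. If $u$ is a $C^2$ solution, then $(u_{tX}-u)/t\to-Xu$ in $C^1_c$. So $u$ is stationary, $Q(X)$ is the second variation of $I$ along $Xu$, and $Q$ has index at most $k$. For local minimizers the proof of Lemma \ref{reduction}(b) applies unchanged. Propositions \ref{propq} and \ref{abstract} give the result. \hfill$\Box$

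\begin{remark}\label{sharp2}
For $n=2$ there are nonradial finite energy solutions of $-\Delta u=\nabla F(u)$ with Morse index one. Let $w$ be the positive radial ground state of $-\Delta w+w=w^3$ in $\R^2$. The operator $L=-\Delta+1-3w^2$ has one negative eigenvalue, and its kernel is spanned by $\partial_1w,\partial_2w$ \cite{We,Kw}. We can write $|Dw|^2=R(w)$, where $R\in C^1(\R)$ is smooth on $(0,w(0))$; indeed $R'(w)=2w''$. For $0\leq K\in C_c^\infty(0,w(0))$ and $(t,v)\in\R\times\R^2$ set
$$
F(t,v)=\frac{t^4}4-\frac{t^2}2-3\eps^2\int_0^t\tau R(\tau)\,d\tau+\frac{3t^2-1}2|v|^2-\frac{K(t)}{8\eps^2}\big(|v|^2-\eps^2R(t)\big)^2 .
$$
Then $F\in C^2$, and $u=(w,\eps Dw)$ is a nonradial solution. Its linearized operator differs by a potential of size $O(\eps)$ from $L\oplus L_K$, where $L_K=L+K(w)\,Dw\otimes Dw$.

The rotated gradient $(Dw)^\perp$ lies in the kernel of $L_K$. We claim that $L_K$ is positive on its orthogonal complement for some $K$. Otherwise take $K_h\uparrow\infty$ on $(0,w(0))$, and unit vectors $\varphi_h$ in that complement with $\langle L_{K_h}\varphi_h,\varphi_h\rangle\leq0$. They are bounded in $H^1$, and $3\int w^2|\varphi_h|^2\geq1$. So a weak limit $\varphi$ is nonzero, has the form $\psi\,\theta^\perp$, and satisfies
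$$
\langle L\varphi,\varphi\rangle=\langle(L+r^{-2})\psi,\psi\rangle\leq0 .
$$
But $L+r^{-2}$ has the positive ground state $-w'$, with eigenvalue zero. Thus $\varphi$ is a multiple of $(Dw)^\perp$, a contradiction.

For such a $K$, the operator $L\oplus L_K$ has one negative eigenvalue and a kernel of dimension three, and the rest of its spectrum is bounded below by a positive number. For every $\eps>0$ the kernel of the linearization contains the three independent functions $\partial_1u,\partial_2u,\partial_\theta u$. Hence $u$ has Morse index one for small $\eps$.
\end{remark}

\end{document}
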